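# Balanced Resampling: Model-Free Standard Errors When the Dimension Is Proportional to the Sample Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the dimension is proportional to the sample size, the bootstrap, the jackknife and subsampling give inconsistent standard errors, and the known repairs are tied to a particular estimator or data model. We give a single resampling scheme that is consistent in this regime and only evaluates the statistic on subsamples. It combines pairs of subsamples with signed weights that balance out their overlap. Consistency and asymptotically exact intervals are proved for smooth regression M-estimators, ridge logistic regression and linear spectral statistics, without Gaussian or independent coordinates. We also find the exact minimax bias of resampling variance estimators. A reserve of $r$ observations makes the variance of every statistic of $N$ observations estimable with vanishing relative bias if and only if $r/\sqrt N\to\infty$.

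## 1 Introduction

Resampling is attractive because one recipe attaches a standard error to almost any statistic. This breaks down when the number of variables $p$ is comparable to the number of observations $n$, as is common in genomics. El Karoui and Purdom (2018) showed that for a single regression coefficient the pairs bootstrap and the jackknife are then too wide, and the residual bootstrap is too narrow. Clarté et al. (2024) found similar failures, including that of subsampling, for regularized regression. Spectral statistics are also affected (El Karoui and Purdom, 2019).

Existing repairs use extra structure. Those of El Karoui and Purdom (2018) and Zhao and Candès (2022) rely on models for the design or the response. The leave-out method of Kline et al. (2020) uses the linearity of least squares. For spectral statistics, Lopes et al. (2019) assume independent components, Wang and Lopes (2023) assume an elliptical law, and Dette and Rohde (2024) need a subset of coordinates whose spectrum represents the whole. To our knowledge, it has remained open whether one scheme that only refits the statistic can be consistent across estimators and designs in this regime.

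We answer this question positively, starting from an idea of Yang et al. (2021). They index each relabeling of a two-sample data set by a *coefficient of unbalance* $\xi$, which measures how much of the original contrast survives. They trace a loss of power to the relabelings with $\xi\ne0$, and keep only the *balanced* ones, with $\xi=0$. In variance estimation the corresponding coefficient is the overlap between two subsamples. Two nearly complete subsamples cannot have zero overlap. However, a signed mixture of large overlaps can behave like zero overlap for all statistics at once.

Section 2 constructs this mixture, bounds its bias, and determines the smallest bias that resampling can achieve. Section 3 shows that the estimator concentrates, which gives confidence intervals. Section 4 verifies the conditions for regression and spectral statistics. Related ideas and limitations are discussed in Section 5. Proofs are in the appendices.

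## 2 Balanced Variance Estimator

Let $Z_1,\dots,Z_n$ be independent with common law $P$. Let $T_k$ be a symmetric, square integrable statistic of $k$ observations, with variance $v_k$. Both $P$ and $T_k$ may depend on $n$. Write $T(A)$ for the statistic computed from the observations indexed by $A$.

We use subsamples of size $N=n-r$, where $1\le r\le N$, and call $r$ the *reserve*. This section estimates $v_N$. Section 3 passes to $v_n$.

### 2.1 Gaussian model

Let $Z_i\sim N_p(\mu,I)$, and estimate $\|\mu\|^2$ by the average of $\langle Z_i,Z_k\rangle$ over pairs $i<k\le N$. Then

$$v_N=\sigma_1^2+\sigma_2^2,\qquad \sigma_1^2=\frac{4\|\mu\|^2}{N},\qquad \sigma_2^2=\frac{2p}{N(N-1)} .$$

The two terms come from the linear and quadratic parts of the statistic. The jackknife estimates $\sigma_1^2+2\sigma_2^2$ (Efron and Stein, 1981). When $p\asymp N$ and $\|\mu\|\asymp1$, it is therefore wrong by a factor that depends on $\mu$. For an M-estimator, parts of every order can contribute, in unknown proportions.

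### 2.2 Resampling distribution

A *swap of size* $D\le r$ draws a uniform $N$-subset $A$ of $\{1,\dots,n\}$. It forms $B$ by exchanging $D$ random members of $A$ for $D$ random non-members. The difference

$$\Delta=T(A)-T(B)$$

does not involve $ET_N$, however large that mean is.

The decomposition of Hoeffding (1948) gives numbers $\sigma_j^2\ge0$, with $\sum_{j=1}^N\sigma_j^2=v_N$, such that

$$\operatorname{Cov}(T(A),T(B))=\sum_{j=1}^N\sigma_j^2\phi_D(j),\qquad 
\phi_D(j)=\frac{\binom{N-D}{j}}{\binom Nj}=\frac{\binom{N-j}{D}}{\binom ND}. \tag{1}$$

Consequently,

$$\tfrac12E\Delta^2=\sum_{j=1}^N\sigma_j^2\{1-\phi_D(j)\}. \tag{2}$$

The overlap $\xi=1-D/N$ plays the role of the coefficient of unbalance. For fixed $j$ we have $\phi_D(j)\approx\xi^j$. The case $j=2$ parallels the permutation correlation $\xi^2$ in Appendix D of Yang et al. (2021).

A balanced swap, with $\xi=0$, makes (2) equal to $v_N$. But it requires $N\le n/2$, which doubles the ratio of dimension to sample size and changes the variance being estimated. For an unbalanced swap, the weight on $\sigma_2^2$ is $1+(N-D)/(N-1)$ times the weight on $\sigma_1^2$. Thus when $r=o(n)$, no rescaling or positive mixture of swaps is correct even in the Gaussian model.

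### 2.3 Proposed solution: balanced mixtures of swaps

Choose positive integers $K$ and $d$ with $Kd\le r$ and $d\le N/2$, and put $\xi_1=1-d/N$. Let $\mathrm{Ch}_K$ be the Chebyshev polynomial of degree $K$. Define weights $c_l$ by

$$q(x)=\sum_{l=0}^Kc_lx^l=\frac{\mathrm{Ch}_K(2x/\xi_1-1)}{\mathrm{Ch}_K(2/\xi_1-1)}. \tag{3}$$

The estimator is computed as follows.

1. For $l=1,\dots,K$, draw $l$ independent uniform $d$-subsets of $\{1,\dots,N\}$. Let $D_l$ be the size of their union. Perform a swap of size $D_l$ and record $\Delta^2/2$.
2. Repeat Step 1 independently $n$ times. Let $Q_l$ be the average of the values recorded at level $l$.
3. Report $\widehat V=\sum_{l=1}^Kc_lQ_l$.

This takes $2Kn$ evaluations of the statistic. The weights do not depend on the statistic, the dimension or $P$.

**Theorem 1.** *For every $P$ and every symmetric square integrable $T_N$,*

$$|E\widehat V-v_N|\le 2\exp\big(-2K\sqrt{d/N}\big)\,v_N .$$

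*Moreover, $\sum_l|c_l|\le10^K$.*

### 2.4 Size of the reserve

Taking $d=1$ and $K=r$ gives relative bias at most $2e^{-2r/\sqrt N}$. The scale $\sqrt N$ cannot be improved.

Call a rule a *resampling estimator* if it is a measurable function of the data and of the values of $T_N$ at $N$-tuples of observed points, with repeats allowed. We require its absolute value to be at most a constant times one plus the largest square of these values. The constant may depend on $n$. Auxiliary randomness can be averaged out without changing the bias.

**Theorem 2.** *The smallest $b$ for which some resampling estimator $V$ satisfies $|EV-v_N|\le b\,v_N$ for all $P$ and $T_N$ is*

$$\eta(N,r)=\min\Big\{\max_{1\le j\le N}|h(j)|:\ h\text{ a polynomial},\ \deg h\le r,\ h(0)=1\Big\}.$$

*As $N\to\infty$, $\eta(N,r)\to0$ if and only if $r/\sqrt N\to\infty$.*

Exact unbiasedness needs $r=N$, since $h$ must then have $N$ roots. This recovers the half-sample restriction on unbiased estimators such as that of Wang and Lindsay (2014). Asymptotic unbiasedness needs only a vanishing fraction of the sample.

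## 3 Quantification of the Variation of the Estimator

Signed weights amplify noise, so small bias is not enough. From now on take

$$d=\lfloor nK^{-3/2}\rfloor,\qquad r=Kd,\qquad K\ge4. \tag{4}$$

Two independent swaps give nearly uncorrelated differences, because the four overlaps between their subsamples are nearly equal and enter with cancelling signs. This yields concentration whenever a joint central limit theorem holds.

**Theorem 3.** *Fix $K$ and let $U(A)=(T(A)-ET_N)/\sqrt{v_N}$. Suppose that $U(A)^2$ is uniformly integrable in $n$. Suppose also that, uniformly over $N$-subsets $A_1,\dots,A_4$, the bounded Lipschitz distance from the law of $(U(A_k))_{k\le4}$ to the centered Gaussian law with the same covariance tends to zero. Then*

$$|\widehat V/v_N-1|\le2e^{-2K^{1/4}}+o_P(1).$$

The next result proves the required limit theory from conditions that can be checked by differentiation. A law on a Euclidean space has *Poincaré constant* at most $C$ if $\operatorname{Var}f\le C\,E\|\nabla f\|^2$ for all locally Lipschitz $f$. Derivatives of $T_k$ are taken in all coordinates of all observations. Matrix norms are operator norms unless marked otherwise. Constants $c,C>0$ do not depend on $n$.

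**Theorem 4.** *Let $K\to\infty$ with $K=o(\log n)$, and let $P$ have Poincaré constant at most $C$. For $k\in\{N,n\}$, suppose that $T_k$ is twice continuously differentiable, with derivatives of at most polynomial growth, and that*

$$E\|\nabla T_k\|^4\le C,\qquad E\|\nabla^2T_k\|^4\le Cn^{-c}. \tag{5}$$

*Suppose also that*

$$v_n-v_N\to0. \tag{6}$$

*Then $E|\widehat V-v_n|\to0$. If $\liminf v_n>0$, then*

$$\frac{T_n-ET_n}{\widehat V^{1/2}}\ \xrightarrow{d}\ N(0,1).$$

In the last statement $\widehat V>0$ with probability tending to one. The interval $T_n\pm z_{1-\alpha/2}\widehat V^{1/2}$ therefore covers $ET_n$ with limiting probability $1-\alpha$.

Condition (5) does not force approximate linearity. In the Gaussian model with $\mu=0$ and $p\asymp n$, it holds for $\sqrt n\,T_n$, which has no linear part. Condition (6) says that discarding a vanishing fraction of the sample leaves the variance asymptotically unchanged.

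## 4 Regression and Spectral Statistics

Let $Z_i=(x_i,y_i)\in\mathbb R^p\times\mathbb R$ with $p\le Cn$. We make the following assumption.

**(D)** The law of $Z_i$ has Poincaré constant at most $C$. Also $|Ey_i|\le C$, and $\langle u,x_i\rangle$ has sub-Gaussian norm at most $C$ for every unit vector $u$.

This covers every $C$-Lipschitz image of a standard Gaussian vector with bounded mean. The coordinates may be nonlinearly dependent, and no regression model is assumed. Put $S_k=n^{-1}\sum_{i\le k}x_ix_i^\top$.

Fix a convex loss $\rho$ whose derivative $\psi$ is twice continuously differentiable, with $\psi'$ and $\psi''$ bounded. Define

$$\hat\beta_k=\arg\min_\beta\ \frac1n\sum_{i\le k}\rho(y_i-x_i^\top\beta)+\frac\lambda2\|\beta\|^2 .$$

**Theorem 5.** *Assume (D), and let $K\to\infty$ with $K=o(\log n)$. The conclusions of Theorem 4 hold for each of the following statistics, where $u$ is any deterministic unit vector.*

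*(a) $T_k=\operatorname{tr}f(S_k)$, for a fixed $f\in C^2(\mathbb R)$ with $f''$ of at most polynomial growth.*

*(b) $T_k=\sqrt n\,u^\top\hat\beta_k$, with fixed $\lambda>0$.*

*(c) $T_k=\sqrt n\,u^\top\hat\beta_k$, with $\lambda=0$, provided that $\inf\psi'>0$ and $\limsup_nE\|S_{N-1}^{-1}\|^m<\infty$ for every $m$.*

Part (a) estimates the law of a centered linear spectral statistic without estimating the population spectrum or fitting a data model.

Part (b) allows $p>n$. It includes ridge logistic regression without an intercept: replace $x_i$ by its product with the label $\pm1$, set $y_i=0$, and take $\rho(t)=\log(1+e^t)$. Under a logistic model with centered Gaussian covariates of bounded covariance, this product is strongly log-concave and satisfies (D).

In part (c), the moment condition holds for centered Gaussian designs with covariance eigenvalues in $[c,C]$ and $\limsup p/n<1$. This follows from the smallest singular value bound of Chen and Dongarra (2005).

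Suppose further that $y_i=x_i^\top\beta+\varepsilon_i$, that $\rho$ is even, and that the errors are symmetric given $x_i$. They may be heteroscedastic. Then $\hat\beta_n-\beta$ has a symmetric law. So, provided $\liminf v_n>0$,

$$u^\top\hat\beta_n\pm z_{1-\alpha/2}\big(\widehat V/n\big)^{1/2}$$

is an asymptotically exact interval for the true $u^\top\beta$. This is the performance requirement studied by El Karoui and Purdom (2018). For independent Gaussian errors of fixed variance, $\liminf v_n>0$ follows from the Cramér–Rao bound.

## 5 Discussion

The negative results cited in Section 1 might suggest that refitting alone cannot recover sampling variability in high dimensions. Our results show that it can. The information lies in how the disagreement between two fits changes with their overlap. Bellec and Koriyama (2024) characterize the correlation between overlapping fits for robust and logistic regression under Gaussian designs. We measure the dependence on overlap by refitting, and need no formula for it.

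Several ingredients have precedents. Efron and Stein (1981) proposed removing the quadratic term of the jackknife bias, and Bousquet and Houdré (2019) give alternating higher-order bounds. Replacing truncated inclusion–exclusion by a Chebyshev polynomial is due to Linial and Nisan (1990), who found a square-root threshold in that problem. Wu and Yang (2019) use Chebyshev weights and moment matching for support size estimation. Extrapolation of resampling estimates appears in Bickel and Yahav (1988). The concentration argument adapts the two-permutation criterion of Hoeffding (1952), and (5) is a condition of the type introduced by Chatterjee (2009).

There are three limitations. First, the error bounds for $\widehat V$ decrease only logarithmically in $n$. We do not claim that this rate is optimal, and we have not studied finite-sample performance. Second, the intervals target $ET_n$, so they do not remove shrinkage bias or spectral bias. Third, the conditions are verified only for smooth statistics. The lasso and the unsmoothed Huber loss would require a separate joint limit theorem before Theorem 3 could be applied.

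## Appendix A: Bias of the Balanced Mixture

We prove Theorem 1. By (1), $\phi_D(j)$ is the probability that a uniform $D$-subset of $\{1,\dots,N\}$ misses a fixed $j$-set. The union in Step 1 is uniform given its size, so

$$E\phi_{D_l}(j)=\phi_d(j)^l .$$

Since $q(1)=1$, equation (2) gives

$$E\widehat V=\sum_{j=1}^N\sigma_j^2\{1-q(\phi_d(j))\}.$$

For $j\ge1$ we have $0\le\phi_d(j)\le\xi_1$. At these points the numerator of (3) is at most one in absolute value.

Put $s=\sqrt{d/N}$ and $y=2/\xi_1-1$. The denominator satisfies

$$\mathrm{Ch}_K(y)\ge\tfrac12\big(y+\sqrt{y^2-1}\big)^K=\tfrac12\Big(\frac{1+s}{1-s}\Big)^K\ge\tfrac12e^{2Ks}.$$

This proves the bias bound.

All roots of $q$ are positive, so its coefficients alternate in sign. Since $\xi_1\ge1/2$, we obtain $\sum_l|c_l|=|q(-1)|\le\mathrm{Ch}_K(5)\le10^K$. ∎

## Appendix B: Minimax Bias

We prove Theorem 2. Write $\eta=\eta(N,r)$.

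**Upper bound.** By (1), $\phi_D$ is a polynomial in $j$ of degree exactly $D$, with $\phi_D(0)=1$. Expand an optimal $h$ as $\sum_{D=0}^ra_D\phi_D$, so that $\sum a_D=1$. Average $\Delta^2/2$ over all swaps of size $D$, and combine these averages with weights $a_D$. By (2), the result has mean $\sum_j\sigma_j^2\{1-h(j)\}$, which is within $\eta v_N$ of $v_N$.

**Lower bound.** Assume $\eta>0$. It is the distance in $\ell_\infty^N$ from the vector of ones to the span of the vectors $(j^k)_{j\le N}$, $1\le k\le r$. By duality there are $w_1,\dots,w_N$ with

$$\sum_j|w_j|=1,\qquad \sum_jw_j=\eta,\qquad \sum_jw_jj^k=0\quad(1\le k\le r).$$

Set $w_0=-\eta$, and let $w_j^\pm$ be the positive and negative parts. Then

$$\sum_{j=0}^Nw_j^+\phi_D(j)=\sum_{j=0}^Nw_j^-\phi_D(j)\quad(0\le D\le r), \tag{7}$$

while $v^\pm:=\sum_{j\ge1}w_j^\pm=(1\pm\eta)/2$.

Let $P$ be uniform on $[0,1]$, divided into $M$ equal bins. Draw an independent standard Gaussian $\gamma_S$ for every set $S$ of bins, including the empty set. If the $N$ arguments occupy a set $I$ of $N$ distinct bins, define

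$$T^\pm=\sum_{j=0}^N\Big(w_j^\pm\Big/\tbinom Nj\Big)^{1/2}\sum_{S\subset I,\ |S|=j}\gamma_S .$$

Otherwise put $T^\pm=0$. For each $\gamma$ these are bounded symmetric statistics. At each argument they are centered Gaussian in $\gamma$, with variance at most one.

The variance under $P$ is half the expected squared difference between the values on two independent samples. As $M\to\infty$, these samples occupy $2N$ distinct bins with probability tending to one. Hence $E_\gamma\operatorname{Var}_PT^\pm\to v^\pm$.

Now condition on $n$ observations in distinct bins. Tuples with repeats give the value zero. The remaining values are jointly Gaussian in $\gamma$, with covariances given by (7). Thus the estimator's input has the same law under both signs. By the growth condition, samples with a shared bin contribute $o(1)$ to its mean.

Average the assumed bias bound over $\gamma$. For a common number $m_M$ we get

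$$|m_M-v^\pm|\le b\,v^\pm+o(1).$$

Therefore $\eta=v^+-v^-\le b(v^++v^-)=b$.

**Threshold.** Theorem 1 and the lower bound give $\eta\le2e^{-2r/\sqrt N}$.

Conversely, Buhrman et al. (1999) show that a polynomial approximating OR on $\{0,1\}^N$ within $\epsilon\in[2^{-N},1/3]$ has degree at least $c\sqrt{N\log(1/\epsilon)}$. The polynomial $1-h(t_1+\dots+t_N)$ approximates OR within $\eta$. If $\eta\to0$, their bound applies eventually for each fixed $\epsilon$, so $r/\sqrt N\to\infty$. ∎

## Appendix C: Correlation between Swaps

**Lemma 1.** *Let $A,A'$ be independent uniform $N$-subsets, and let $g(o)=\sum_{j\ge0}a_j\binom oj$ with $a_j\ge0$. Then*

$$\operatorname{Var}g(|A\cap A'|)\le \frac{g(N)^2}{n-1}.$$

*Proof.* The overlap is hypergeometric, with mean $\bar o=N^2/n$ and variance $(N-\bar o)^2/(n-1)$. The piecewise linear interpolation of $g$ is nonnegative, nondecreasing and convex on $[0,N]$. Every chord from $\bar o$ therefore has slope between $0$ and $g(N)/(N-\bar o)$. So

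$$|g(o)-g(\bar o)|\le g(N)\,\frac{|o-\bar o|}{N-\bar o}.$$

Square and take expectations. ∎

Let $\omega=(A,B)$ and $\omega'=(A',B')$ be independent swaps at level $l$, with differences $\Delta$ and $\Delta'$. Let $\Gamma$ be a function of two subsets and the data. The four terms below have the same law, so their means cancel and

$$\|\Gamma(A,A')-\Gamma(A,B')-\Gamma(B,A')+\Gamma(B,B')\|_{L^2}\le4\operatorname{sd}\Gamma(A,A'). \tag{8}$$

**Proof of Theorem 3.** Normalize $v_N=1$. For fixed subsets, take $\Gamma(A,A')=\operatorname{Cov}(T(A),T(A'))$. By (1), Lemma 1 and (8), $\operatorname{Cov}(\Delta,\Delta'\mid\omega,\omega')\to0$ in probability.

Let $\chi(t)=\min(t^2,L)$. Joint asymptotic normality now gives

$$\operatorname{Var}\{E_\omega\chi(\Delta)\}=E\operatorname{Cov}\{\chi(\Delta),\chi(\Delta')\mid\omega,\omega'\}\to0,$$

where $E_\omega$ averages over swaps with the data held fixed. Replacing $E_\omega$ by $n$ draws adds variance at most $L^2/n$. Uniform integrability makes $E\{\Delta^2-\chi(\Delta)\}$ uniformly small as $L\to\infty$.

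Hence $Q_l-EQ_l\to0$ in probability for each $l$. Theorem 1 and (4) finish the proof. ∎

**Consistency in Theorem 4.** Rescale the observations so that the Poincaré constant is at most one. The same constant holds for product laws. Such laws have all moments, so polynomial growth justifies differentiating under expectations.

For centered $f$,

$$Ef^4=(Ef^2)^2+\operatorname{Var}f^2\le E\|\nabla f\|^4+4\big(Ef^4\,E\|\nabla f\|^4\big)^{1/2}.$$

Solving this quadratic inequality gives

$$Ef^4\le18\,E\|\nabla f\|^4. \tag{9}$$

Let $G$ and $H$ bound the $L^4$ norms of $\|\nabla T_k\|$ and $\|\nabla^2T_k\|$ for $k\in\{N,n\}$. By (5), we may take $G\le C$ and $H\le Cn^{-c/4}$. By (9), $E\Delta^4\le C$.

Take $\Gamma(A,A')=\langle\nabla T(A),\nabla T(A')\rangle$, with gradients in all $n$ observations. Its gradient is

$$\nabla^2T(A)\nabla T(A')+\nabla^2T(A')\nabla T(A).$$

So its variance given the subsets is at most $4G^2H^2$.

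To compute its conditional mean, let $o=|A\cap A'|$. For $i\in A\cap A'$, condition on $Z_i$. Each coordinate of $\nabla_iT$ is a symmetric function of the other observations, so Hoeffding's decomposition applies. It gives numbers $\tau_j\ge0$ with

$$E(\Gamma\mid A,A')=o\sum_{j\ge0}\tau_j\binom{o-1}{j}=\sum_{j\ge0}(j+1)\tau_j\binom{o}{j+1}.$$

At $o=N$ this equals $E\|\nabla T_N\|^2\le G^2$. Lemma 1 therefore yields

$$\operatorname{Var}\Gamma\le4G^2H^2+G^4/(n-1).$$

Let $\bar Q_l=E_\omega\Delta^2/2$, so that $\nabla\bar Q_l=E_\omega\Delta\nabla\Delta$. By the Poincaré inequality, Cauchy–Schwarz and (8),

$$\operatorname{Var}\bar Q_l\le E\big[\Delta\Delta'\langle\nabla\Delta,\nabla\Delta'\rangle\big]\le4(E\Delta^4)^{1/2}\operatorname{sd}\Gamma\le C(H+n^{-1/2}).$$

Monte Carlo sampling adds variance at most $C/n$. Thus

$$\operatorname{sd}\widehat V\le C\,10^K(H+n^{-1/2})^{1/2}\to0,$$

because $10^K=n^{o(1)}$. Finally, $v_N\le G^2$ and $K\sqrt{d/N}\to\infty$. Theorem 1 and (6) give $E\widehat V-v_n\to0$. ∎

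## Appendix D: Normal Limit

We prove the second assertion of Theorem 4, keeping the notation of Appendix C. Let $T=T_n$, and write $\zeta=(Z_1,\dots,Z_{k-1})$. Define

$$f_k(\zeta,z)=E(T\mid\zeta,Z_k=z)-E(T\mid\zeta),\qquad V_k(\zeta)=\int f_k(\zeta,z)^2\,P(dz).$$

The variables $M_k=f_k(\zeta,Z_k)$ are martingale differences with sum $T-ET$. Their conditional variances are $V_k$, and $\sum_kEV_k=v_n$.

**Conditional variances.** Since $f_k(\zeta,\cdot)$ is centered,

$$\nabla V_k=2E\{f_k(\zeta,Z_k)\nabla_\zeta T\mid\zeta\}.$$

The vector $\nabla_\zeta T$ is symmetric in $Z_k,\dots,Z_n$. We may therefore replace $f_k(\zeta,Z_k)$ by the average of $f_k(\zeta,Z_i)$ over $i\ge k$. That average has conditional mean zero and conditional variance $V_k/(n-k+1)$.

For any unit vector $a$, the Poincaré inequality gives

$$\operatorname{Var}(\langle a,\nabla_\zeta T\rangle\mid\zeta)\le E(\|\nabla^2T\|^2\mid\zeta).$$

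Cauchy–Schwarz then gives

$$\|\nabla V_k\|^2\le\frac{4V_k}{n-k+1}\,E(\|\nabla^2T\|^2\mid\zeta).$$

Apply the Poincaré inequality to $\sqrt{V_k+t}$ and let $t\downarrow0$. This shows that $\operatorname{Var}\sqrt{V_k}\le H^2/(n-k+1)$.

Comparison with an independent copy gives $E|V_k-EV_k|\le3(EV_k\cdot\operatorname{Var}\sqrt{V_k})^{1/2}$. Summing over $k$ and using Cauchy–Schwarz,

$$E\Big|\sum_kV_k-v_n\Big|\le3H\sqrt{v_n(1+\log n)}\to0 .$$

**Lyapunov condition.** The conditional form of (9), with Jensen's inequality, gives $EM_k^4\le18E\|\nabla_kT\|^4$. By symmetry $E\|\nabla_kT\|^2\le G^2/n$. Applying the Poincaré inequality to each $\|\nabla_kT\|^2$,

$$\sum_kE\|\nabla_kT\|^4\le\frac{G^4}{n}+4E\big(\|\nabla^2T\|^2\|\nabla T\|^2\big)\le\frac{G^4}n+4H^2G^2\to0 .$$

The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1) gives $(T-ET)/\sqrt{v_n}\to N(0,1)$ in law. Consistency of $\widehat V$ completes the proof. ∎

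## Appendix E: Derivatives of Spectral Statistics

In the last two appendices, $R=O(b)$ means that every moment of $|R|/b$ is bounded for large $n$, uniformly in any observation index. These bounds may be multiplied, by Hölder's inequality, and summed, by Minkowski's inequality.

Under (D), the usual net argument gives $\|X\|=O(\sqrt n)$ for the design matrix $X$. Also $y_i=O(1)$, since the Poincaré inequality implies exponential tails.

Put $\epsilon=r/n\to0$. By the Poincaré inequality,

$$|\sqrt{v_n}-\sqrt{v_N}|^2\le\operatorname{Var}(T_n-T_N)\le C\,E\|\nabla T_n-\nabla T_N\|^2. \tag{10}$$

So, given (5), condition (6) follows once the right side tends to zero.

We prove Theorem 5(a). The map $S\mapsto\operatorname{tr}f(S)$ is twice continuously differentiable, with gradient $f'(S)$. Its second derivative in a symmetric direction $F$ is at most $\sup|f''|\,\|F\|_F^2$ in absolute value, where the supremum is over an interval containing the spectrum (Lewis and Sendov, 2001). Here that interval can be $[0,\|S_n\|]$, on which $\sup|f'|$ and $\sup|f''|$ are $O(1)$.

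The gradient of $T_k$ in $X$ is $2Xf'(S_k)/n$. Its Frobenius norm is $O(1)$, because $\|X\|_F=O(n)$.

Along $X+tU$ with $\|U\|_F=1$, we have $\|\dot S\|_F\le2\|X\|/n$ and $\ddot S=2U^\top U/n$. Hence the Hessian of $T_k$ has norm $O(1/n)$. This proves (5).

The matrix $S_n-S_N$ has rank at most $r$ and norm $O(1)$, so $\|f'(S_n)-f'(S_N)\|_F=O(\sqrt r)$. The last $r$ rows of $X$ have Frobenius norm $O(\sqrt{rn})$. Therefore $\|\nabla T_n-\nabla T_N\|=O(\sqrt\epsilon)$, and (10) applies. ∎

## Appendix F: Derivatives of M-Estimators

We prove Theorem 5(b) and (c). Every objective used below contains at least $N-1$ observations. In both cases it is strongly convex, and the reciprocal of its modulus is $O(1)$. Evaluating its gradient at zero shows that its minimizer has norm $O(1)$.

In case (c), replacing $\lambda=0$ by $\lambda=n^{-2}$ changes $T_k$ by $O(n^{-3/2})$. Since $10^K=n^{o(1)}$, this does not affect the conclusions. We may thus assume $\lambda>0$. The implicit function theorem then makes $T_k$ twice continuously differentiable, and the formulas below show that its derivatives have polynomial growth.

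**Derivatives.** Fix $k\in\{N,n\}$ and write

$$e=y-X\hat\beta,\quad W=\operatorname{diag}\psi'(e),\quad J=X^\top WX/n+\lambda I,\quad g=J^{-1}u,\quad z=Xg .$$

Then $\|g\|=O(1)$, and both $\|z\|$ and $\|\psi(e)\|$ are $O(\sqrt n)$.

Differentiate $X^\top\psi(e)=n\lambda\hat\beta$ along $(X+tU,y+tw)$, where $\|U\|_F^2+\|w\|^2=1$. With $\dot e=w-U\hat\beta-X\dot\beta$ and entrywise products,

$$nJ\dot\beta=U^\top\psi(e)+X^\top W(w-U\hat\beta),$$

$$nJ\ddot\beta=2U^\top W\dot e+X^\top\{\psi''(e)\dot e^2\}-2X^\top WU\dot\beta .$$

Uniformly over directions, $\|\dot\beta\|=O(n^{-1/2})$ and $\|\dot e\|=O(1)$. Taking inner products with $g$ gives

$$\nabla_yT_k=n^{-1/2}Wz,\qquad \nabla_XT_k=n^{-1/2}\{\psi(e)g^\top-Wz\hat\beta^\top\}, \tag{11}$$

and

$$\|\nabla T_k\|=O(1),\qquad \|\nabla^2T_k\|\le O(n^{-1/2})\,(1+\|z\|_\infty).$$

We show next that $z_i=O(1)$. It follows that $\|z\|_\infty\le\|z\|_4=O(n^{1/4})$, which proves (5).

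**Leave-one-out bound.** This step follows the method of El Karoui et al. (2013). Fix $i$, and let tildes denote the quantities computed without observation $i$. They are independent of $(x_i,y_i)$. Put

$$h=\tilde J^{-1}x_i/n,\qquad b=\tilde Xh .$$

Given the other observations, each $b_j$ has sub-Gaussian norm at most $C\|\tilde X\|\|\tilde J^{-1}\|/n=O(n^{-1/2})$. Conditional use of Minkowski's inequality gives

$$\sum_jb_j^4=O(1/n),\qquad \sum_jb_j^2\tilde z_j^2=O(1). \tag{12}$$

Since $\psi$ is nondecreasing and $x_i^\top h\ge0$, the equation

$$s=\psi(y_i-x_i^\top\tilde\beta-s\,x_i^\top h)$$

has a unique solution. It satisfies $|s|\le|\psi(y_i-x_i^\top\tilde\beta)|=O(1)$.

At $\beta^*=\tilde\beta+sh$, the negative gradient of the full objective equals

$$n^{-1}\tilde X^\top\{\psi(\tilde e-sb)-\psi(\tilde e)+s\tilde Wb\}.$$

By Taylor's theorem and (12), its norm is $O(1/n)$. Strong convexity gives $\|\hat\beta-\beta^*\|=O(1/n)$.

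For $j\ne i$, we have $|e_j-\tilde e_j|\le|s\,b_j|+\|X\|\|\hat\beta-\beta^*\|$. Let $W_{-i}$ be $W$ with row and column $i$ deleted. Then (12) gives

$$\|(\tilde W-W_{-i})\tilde z\|=O(1).$$

Set $J_\circ=\tilde X^\top W_{-i}\tilde X/n+\lambda I$. The Sherman–Morrison formula and the resolvent identity yield

$$|z_i|\le|x_i^\top J_\circ^{-1}u|\le|x_i^\top\tilde g|+\frac{\|x_i\|\,\|J_\circ^{-1}\|\,\|\tilde X\|}{n}\,\|(\tilde W-W_{-i})\tilde z\|=O(1).$$

Here $x_i^\top\tilde g=O(1)$ by independence.

**Change of sample size.** Let unmarked quantities refer to the fit on $n$ observations, and bars to the fit on the first $N$. Extend the vector $\bar\psi=\psi(\bar e)$ and the matrix $\bar W$ by zeros, and put $\bar z=X\bar g$.

For $i>N$, independence gives $\psi(y_i-x_i^\top\bar\beta)=O(1)$. The gradient of the full objective at $\bar\beta$ therefore has norm $O(\sqrt\epsilon)$. It follows that

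$$\|\hat\beta-\bar\beta\|=O(\sqrt\epsilon),\qquad \|\psi(e)-\bar\psi\|+\|W-\bar W\|_F=O(\sqrt{n\epsilon}).$$

The entries of $W-\bar W$ are bounded, so the sum of their fourth powers is $O(n\epsilon)$. Hölder's inequality and $\|z\|_4=O(n^{1/4})$ give

$$\|(W-\bar W)z\|=O(\sqrt n\,\epsilon^{1/4}).$$

Since $g-\bar g=\bar J^{-1}X^\top(\bar W-W)z/n$, we obtain

$$\|g-\bar g\|=O(\epsilon^{1/4}),\qquad \|Wz-\bar W\bar z\|=O(\sqrt n\,\epsilon^{1/4}).$$

Substitution in (11) gives $\|\nabla T_n-\nabla T_N\|=O(\epsilon^{1/4})$. By (10), condition (6) holds, and Theorem 4 applies. ∎
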